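\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{note}[theorem]{Note}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Sp}{\mathbf{S}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\II}{\mathrm{I\!I}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[The critical dimension for total curvature]{The critical dimension for the total curvature inequality in Cartan-Hadamard manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the total Gauss-Kronecker curvature of a convex hypersurface in a Cartan-Hadamard $n$-manifold is at least the volume of the unit sphere if $n\le 7$, and can be arbitrarily small if $n\ge 8$.
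\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M^n$ be a \emph{Cartan-Hadamard manifold}, that is, a smooth, complete and simply connected Riemannian manifold whose sectional curvatures are nonpositive. We call $\Gamma\subset M$ a \emph{convex hypersurface} if it bounds a compact convex set $\Omega$ with nonempty interior. When $\Gamma$ is $\C^{1,1}$, the product $GK$ of its principal curvatures exists almost everywhere, and $\G(\Gamma):=\int_\Gamma GK$ is its \emph{total curvature}. In $\R^n$ this equals the volume $|\Sp^{n-1}|$ of the unit sphere, which suggests the inequality
\begin{equation}\label{eq:main}
\G(\Gamma)\ge|\Sp^{n-1}|.
\end{equation}

\begin{problem}\label{prob}
For which $n$ is \eqref{eq:main} true for all $\C^{1,1}$ convex hypersurfaces in all Cartan-Hadamard $n$-manifolds?
\end{problem}

The Gauss-Bonnet theorem settles $n=2,3$. The general question originates with Willmore and Saleemi \cite{WS}, and was raised by Gromov \cite[p.~66]{BGS}. Ghomi and Spruck \cite[Thm.~7.1]{GS}, extending work of Kleiner \cite{Kl}, proved that \eqref{eq:main} implies the Euclidean isoperimetric inequality in $M$. That inequality, known as the Cartan-Hadamard conjecture, has recently been obtained by other methods, by Chen, Ghomi and Wang \cite{CGW} for $n\le9$ and by OpenAI \cite{OA} for all $n$; see also Lytchak \cite{Ly}. For $n\ge4$, however, \eqref{eq:main} has been known only under additional hypotheses: constant curvature \cite{Bo}, constant curvature near $\Gamma$ \cite{GSt}, nullity at least $n-3$ \cite{Gh1}, or pinched negative curvature together with either small diameter or tight pinching and $n\le5$ \cite{Gh2}.

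Here we solve Problem \ref{prob} in every dimension. An \emph{oval} will mean a $\C^\infty$ convex hypersurface with positive principal curvatures.

\begin{theorem}\label{thm:true}
If $n\le7$, then \eqref{eq:main} holds for every $\C^{1,1}$ convex hypersurface in every Cartan-Hadamard $n$-manifold.
\end{theorem}

\begin{theorem}\label{thm:false}
If $n\ge8$, then for every $\e>0$ there is a Cartan-Hadamard $n$-manifold of negative curvature which contains an oval $\Gamma$ with $\G(\Gamma)<\e$.
\end{theorem}

Thus the hypothesis of \cite[Thm.~7.1]{GS} is automatically satisfied up to dimension $7$, and may fail in every higher dimension. We do not study the case of equality in \eqref{eq:main}.

As in \cite{Gh1,Gh2}, we expand a Chern-Gauss-Bonnet integrand in powers of the ambient curvature, and exploit the sign of the linear term. The new idea is to integrate over the subdifferential of a convex function $u$ on $\Omega$, chosen through a Monge-Amp\`ere equation so that the linear term absorbs the others. The quadratic term is bounded by $5/12$ times the square of the linear one on $4$-dimensional subspaces. If $u$ has $m$-dimensional subdifferentials along a $4$-dimensional set, absorption requires
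\[
4\cdot\frac5{12}\le\frac{m+2}{m},\qquad\text{that is,}\qquad 4+m\le7 .
\]
The counterexamples start from a $4$-manifold on which the constant $5/12$ is attained everywhere, and add $m\ge4$ thin directions to it.

Section \ref{sec:pointwise} contains the pointwise estimates. In Section \ref{sec:measures} we attach curvature measures to convex functions, and describe them on each subdifferential. The main inequality for these measures is proved in Section \ref{sec:balanced}, and the function $u$ is constructed in Section \ref{sec:true}, which yields Theorem \ref{thm:true}. Section \ref{sec:false}, which depends only on Lemma \ref{lem:ovals}, proves Theorem \ref{thm:false}.

\section{Approximation and Pointwise Estimates}\label{sec:pointwise}

We write $d$ for the distance in $M$, $d_X:=d(X,\cdot)$, $\log_x:=\exp_x^{-1}$, and $\nu$ for the outward normal of $\Gamma$. Recall that $\log_x$ is $1$-Lipschitz.

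\begin{lemma}\label{lem:ovals}
For every $\C^{1,1}$ convex hypersurface $\Gamma$ there are ovals $\Gamma_i$ with $\G(\Gamma_i)\to\G(\Gamma)$.
\end{lemma}

\begin{proof}
The function $d_\Omega$ is convex, and has bounded Hessian just outside $\Gamma$ \cite[Prop.~2.8]{GS}. Smooth $d_\Omega+\delta d_o^2$, where $o\in\Omega$, by the Greene-Wu convolution \cite[Prop.~4.8]{GS}. Level sets just outside $\Gamma$ give ovals which converge to $\Gamma$ in $\C^1$ with bounded second fundamental forms. The measure $GK\,d\sigma$ is the pullback by $\nu$ of a fixed smooth form on the unit tangent bundle, and pullbacks converge weakly when maps converge uniformly with bounded Lipschitz constants. See \cite{Gh3} for a more general statement.
\end{proof}

By \cite[Prop.~3.3]{GS}, if $\Gamma$ is an oval in $M$, the boundaries of the thin tubular neighborhoods of $\Omega$ in $M\times\R$ are $\C^{1,1}$ convex hypersurfaces whose total curvatures tend to $\G(\Gamma)|\Sp^n|/|\Sp^{n-1}|$. Hence \emph{it is enough to prove Theorem \ref{thm:true} for ovals in dimension $7$.}

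Let $R$ be an algebraic curvature tensor with nonpositive sectional curvature on a Euclidean space $V$ of dimension $k\ge4$. For a basis $e_a$, put $\Theta_{ab}:=R(\cdot,\cdot,e_a,e_b)$, with the sign chosen so that $\Theta_{ab}(e_a,e_b)\le0$. For a set $I=\{i_1,\dots,i_{2j}\}$ of indices, let
\[
P_I:=\frac{(-1)^j}{2^jj!}\sum_{a_1,\dots,a_{2j}\in I}\epsilon_{a_1\dots a_{2j}}\,
(\Theta_{a_1a_2}\wedge\dots\wedge\Theta_{a_{2j-1}a_{2j}})(e_{i_1},\dots,e_{i_{2j}})
\]
be the Pfaffian of $-R$ on their span, where $\epsilon$ is the sign relative to $(i_1,\dots,i_{2j})$. Then $P_I\ge0$ for $|I|=2$, and also for $|I|=4$ by a theorem of Milnor \cite{Ch}. If $Q$ is a positive definite quadratic form which is diagonal in this basis, with $Q(e_a)=\lambda_a$, set
\begin{equation}\label{eq:Ej}
E_j(Q):=\sum_{|I|=2j}P_I\prod_{a\in I}\lambda_a^{-1},\qquad E_0:=1 .
\end{equation}
This does not depend on the basis: it is the $j$th Gauss-Bonnet curvature of $-R$ with respect to the inner product $Q$. Note that $E_j\det Q$ is a polynomial in $Q$.

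\begin{lemma}\label{lem:pfaffian}
We have $E_2\le\gamma_kE_1^2$, where $\gamma_k:=\frac56(1-\frac2k)$. Thus $\gamma_4=\frac5{12}$, $\gamma_5=\frac12$, and $\gamma_6=\frac59$. If $k=6$, then also $E_3\ge-E_1E_2/9$.
\end{lemma}

\begin{proof}
Use $Q$ as the inner product, and let $A:=-R$, regarded as an operator on $\Lambda^2V$ with the Hilbert-Schmidt norm. Then $E_1=\tr A$, and
$2E_2=|A|^2-|\Ric|^2+E_1^2$, where $\Ric$ is the Ricci tensor of $A$. For a standard Gaussian vector $X$ and the Jacobi operators $A_X$, $A'_X$ of two curvature tensors, one has the classical identities
\[
\mathbf{E}\tr(A_XA'_X)=\langle\Ric,\Ric'\rangle+6\langle A,A'\rangle,\qquad
\mathbf{E}(\tr A_X)^2=4E_1^2+2|\Ric|^2 .
\]
Since $A_X\ge0$, we have $\tr A_X^2\le(\tr A_X)^2$, and so $6|A|^2\le4E_1^2+|\Ric|^2$. Hence $E_2\le\frac56E_1^2-\frac5{12}|\Ric|^2$. The first claim follows from $|\Ric|^2\ge4E_1^2/k$.

For $k=6$, let $A'$ be the gradient at $A$ of the cubic $E_3$ on the space of curvature tensors. The sectional curvature of $A'$ on a plane is the Pfaffian of $A$ on the orthogonal complement, which is nonnegative. So $A'_X\ge0$ and $\tr\Ric'=2E_2$. As $\langle A,A'\rangle=3E_3$ and $\Ric\le E_1$, the first identity gives $0\le 2E_1E_2+18E_3$.
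\end{proof}

\begin{lemma}\label{lem:concave}
The functions $(\det Q)^{1/k}$, $E_1^{-1/2}$ and $E_2^{-1/4}$ are concave and nondecreasing in $Q$, unless the $E_j$ in question vanishes identically. The function $E_2\det Q$ is constant if $k=4$, and is nondecreasing, superadditive, and homogeneous of degree $k-4$ if $k\ge5$.
\end{lemma}

\begin{proof}
Any two positive forms are diagonal in a common basis, where \eqref{eq:Ej} has nonnegative coefficients for $j=1,2$. Geometric means are concave, and so is $(\sum f_i^{-r})^{-1/r}$ for $r>0$ and positive concave functions $f_i$.
\end{proof}

\section{Curvature Measures of Convex Functions}\label{sec:measures}

In Sections \ref{sec:measures}--\ref{sec:true} we take $n=7$, and $\Omega$ is a compact convex set bounded by an oval. Constants $C$ are uniform for $\Omega$ inside a fixed bounded subset of $M$.

Denote points of $TM$ by $(x,p)$, and put $s:=|p|^2/2$. In an oriented orthonormal frame, let $e^a$ be the coframe, $\Theta_{ab}$ the curvature forms, and $\theta_a$ the components of the covariant differential of $p$. Define $n$-forms on $TM$ by $\Psi:=\bigwedge_a(e^a+\theta_a)$ and
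\[
\Phi_j:=\frac{(-1)^j}{2^jj!\,(n-2j)!}\sum\epsilon_{a_1\dots a_n}\Theta_{a_1a_2}\wedge\dots\wedge\Theta_{a_{2j-1}a_{2j}}\wedge\theta_{a_{2j+1}}\wedge\dots\wedge\theta_{a_n}.
\]
The Thom form $e^{-s}\sum(-1)^j\Phi_j$ of Mathai and Quillen \cite{MQ} is closed. Rescaling $p$ shows that $d\Phi_j=-ds\wedge\Phi_{j+1}$, and clearly $ds\wedge\Phi_0=0$.

Fix a small $\eta>0$ and a smooth function $a_0(s)\ge0$ of integral $1$, supported in $[\frac12,\frac12+\eta]$. Put $a_{j+1}(s):=\int_s^\infty a_j$. Then
\[
\Phi:=a_0\Phi_0-a_1\Phi_1+a_2\Phi_2-a_3\Phi_3
\]
is closed, and supported in $\{|p|<2\}$. With $\chi:=(\frac12-s)_+$, we have
\begin{equation}\label{eq:weights}
a_1=1\ \text{ for }|p|\le1,\qquad |a_2-\chi|\le\eta,\qquad|a_3-\chi^2/2|\le\eta .
\end{equation}

Let $u$ be a Lipschitz convex function on $\Omega$. Its \emph{subdifferential} at $x$ is
\[
F_x:=\{p\in T_xM\mid u(x')\ge u(x)+\langle p,\log_xx'\rangle\text{ for all }x'\in\Omega\},
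\]
and $G_u\subset TM$ is the union of these sets. At boundary points $F_x$ is invariant under adding positive multiples of $\nu$. For $z\in M$, let $x(z)$ minimize $u+d_z^2/2$ on $\Omega$. This map is $1$-Lipschitz \cite[Thm.~2.2.22]{Ba}, and $z\mapsto(x(z),\log_{x(z)}z)$ is a locally bi-Lipschitz parametrization of $G_u$, whose inverse is $\exp$. We use it to orient $G_u$, and regard $\Psi$ and $\Phi_j$ as measures on $G_u$.

\begin{lemma}\label{lem:flux}
Let $c_\eta:=\int_0^\infty a_0(t^2/2)\,t^6dt\ge1$.
\begin{enumerate}
\item[(i)] $\int_{G_u}\Phi=c_\eta|\Sp^6|$.
\item[(ii)] On $G_u\cap\{|p|\le r\}$, the total variations of $\Phi_j$ and $\Psi$ are at most $C_r(\diam\Omega)^{2j}$ and $C_r$ respectively.
\item[(iii)] If convex functions on $M$ converge locally uniformly, and the sets $\Omega$ converge in the Hausdorff distance, then the measures of the restricted functions converge weakly.
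\end{enumerate}
\end{lemma}

\begin{proof}
Moving $x(z)$ along geodesics to a fixed point $o$ gives a homotopy, along which $|p|\to\infty$ uniformly as $z\to\infty$, from $G_u$ to $T_oM$. So Stokes' theorem gives (i). For (ii), parametrize $G_u$ by means of $\lambda u$, where $\lambda=\diam\Omega$. Then $z$ ranges in a ball of radius $(1+r)\lambda$, while $|e^a|\le1$ and $|\theta_a|\le C_r/\lambda$. In (iii) the parametrizations converge locally uniformly with bounded Lipschitz constants.
\end{proof}

For $p\in F_x$, the \emph{second subderivative} of $u$, extended by $+\infty$ outside $\Omega$, is
\[
Q_p(X):=\liminf_{t\downarrow0,\;X'\to X}\frac{2}{t^2}\Big(u(\exp_xtX')-u(x)-t\langle p,X'\rangle\Big)\in[0,\infty].
\]

\begin{lemma}\label{lem:fibers}
Disintegrate the measures on $G_u$ over $x$, with respect to a common measure on $\Omega$. For almost every $x$ the following hold on the relative interior $F$ of $F_x$, where $m:=\dim F$.
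\begin{enumerate}
\item[(i)] $Q_p$ is finite precisely on a subspace $V$, which is independent of $p$ and orthogonal to the directions of $F$. It is a quadratic form on $V$, and is concave in $p$.
\item[(ii)] The conditional measures of $\Psi$ and $\Phi_j$ are $\omega\det(I+Q_p)\,dp$ and $\omega\,E_j(Q_p)\det Q_p\,dp$. Here $\omega>0$, $dp$ is Lebesgue measure on $F$, and $E_j$ is formed with $R|_V$, being zero if $2j>k:=\dim V$.
\item[(iii)] Suppose $k\ge4$ and $m\ge1$, and let $l:=7-k-m$. Then $\omega$ is constant if $l=0$, and otherwise
$\omega((1-t)p+tp')\ge(1-t)^l\omega(p)+t^l\omega(p')$ for $0\le t\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Being a lower limit of affine functions of $p$, $Q_p(X)$ is concave. Since it is nonnegative, the set where it is finite is the same for all $p\in F$. That set is orthogonal to the directions of $F$, because otherwise the first order term would not vanish.

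In suitable local coordinates $\Omega$ is convex, and so is $\hat u:=u+C|x|^2$. We use two facts from Euclidean convex analysis. The first is that wherever $G_u$ has a tangent plane, $V$ is a subspace, $Q_p$ is quadratic on it, and the plane is
\begin{equation}\label{eq:plane}
\{(X,\,Q_pX+Y)\mid X\in V,\ Y\in V^\perp\}
\end{equation}
in the horizontal and vertical splitting \cite[Thm.~13.40]{RW}. The second is the theorem of Caravenna and Daneri \cite{CD}: the conditional measures of Lebesgue measure on the faces of a finite convex function are equivalent to the Hausdorff measures of these faces. We apply it to the conjugate of $\hat u+|x|^2/2$, whose faces are translates of the $F_x$. It follows that, for almost every $x$, the conditional measures are absolutely continuous and $G_u$ has a tangent plane at almost every point of $F$. This proves (i), by continuity of concave functions.

The planes \eqref{eq:plane} form a connected family containing the vertical plane. The differential of $\exp$ is injective on each of them, since $|J|^2$ is convex for Jacobi fields $J$. So our orientation is the one with $\Psi>0$, and evaluating the forms on \eqref{eq:plane} gives (ii).

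For (iii), split the coordinates as $(x_1,x_2)\in\R^k\times\R^{7-k}$, so that $V$ is a graph over $\R^k$, and let $(p_1,p_2)$ be the coordinates of the subgradient of $\hat u$. By \eqref{eq:plane}, the measure with conditional densities $\omega$ equals $|dx_1\wedge dp_2|$ times a function of $x$. Furthermore $p_2$ maps $F_x$ bijectively onto the subdifferential at $x_2$ of $w:=\hat u(x_1,\cdot)$, and almost every $p_2$ determines $x_2$. So, by Fubini's theorem, $\omega$ is proportional to the conditional density of Lebesgue measure in $\R^{7-k}$ on an $m$-dimensional subdifferential of the convex function $w$.

Write $x_2=(y',y'')\in\R^l\times\R^m$ and $p_2=(\xi',\xi)$. Fix a simplex $\Delta\subset\R^m$ with vertices $\xi_i$. Let $Y$ be the set of points where $\partial w$ is $m$-dimensional and its projection to $\R^m$ contains $\Delta$ in its interior. Set
\[
w_\xi(y'):=\inf_{y''}\big(w(y',y'')-\langle\xi,y''\rangle\big).
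\]
For $(y',y'')\in Y$ and $\xi\in\Delta$, the infimum is attained only at $y''$, so $Y$ is a graph over a set $Y'$. Moreover $\partial w_\xi(y')$ is the single point $\xi'$ with $(\xi',\xi)\in\partial w(y',y'')$, which is affine in $\xi$. Thus, for $\xi=\sum t_i\xi_i$, the functions $w_\xi$ and $\sum t_iw_{\xi_i}$ have the same gradient on $Y'$. Consequently the slice at $\xi$ of the subdifferentials over a Borel subset of $Y$ has volume given by the Monge-Amp\`ere measure of $\sum t_iw_{\xi_i}$. This is a homogeneous polynomial of degree $l$ in the $t_i$, whose coefficients are the nonnegative mixed Monge-Amp\`ere measures. So on $\Delta$ the density $\omega$ is such a polynomial with nonnegative coefficients. Letting $\Delta$ range over rational simplices gives (iii).
\end{proof}

\section{An Inequality for Balanced Functions}\label{sec:balanced}

We begin with two elementary inequalities. Let $\B$ be the open unit ball of a Euclidean space, $\chi=(1-|p|^2)_+/2$, and $F$ be a relatively open convex set of dimension $m\le3$ which meets $\B$. Let $q$ be a positive function on $F$, which is concave if $m=2$ and constant if $m=3$; in these cases extend it upper semicontinuously to the closure of $F$. Choose $p_0$ in that closure to maximize $\chi^{5/2}q$ if $m=2$, and to maximize $\chi$ otherwise. Put $\rho^2:=1-|p_0|^2$.

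We use polar coordinates $p=p_0+t(\vartheta-p_0)$, where $\vartheta$ ranges over the unit vectors in the affine span of $F$, and write $dp=t^{m-1}dt\,d\vartheta$. Call a ray \emph{full} if $\vartheta\in F$. With $b:=\langle p_0,\vartheta-p_0\rangle/\rho^2$, we have $1-2b=|\vartheta-p_0|^2/\rho^2$. So $b\le\frac12$, and
\begin{equation}\label{eq:chi}
\hat\chi:=\frac{1-|p|^2}{2\rho^2}=\frac12\big(1-2bt-(1-2b)t^2\big).
\end{equation}
Note that $bt=\langle p_0,p-p_0\rangle/\rho^2$ is affine in $p$. Let $\lambda=0,\frac45,\frac25$ for $m=1,2,3$ respectively, and define
\[
v:=(1-\lambda bt)_+^{5/2},\quad
I_0:=\int_{\text{full}}\frac{(v^2q)(\vartheta)}{1-b}\,d\vartheta,\quad
I_1:=\int_{F\cap\B}vq,\quad I_2:=\int_{F\cap\B}\hat\chi q .
\]

\begin{lemma}\label{lem:ball}
If $m=2$ or $3$, then $b\ge-\frac15$ on full rays, and $I_0I_2\le\frac m{m+2}I_1^2$.
\end{lemma}

\begin{proof}
\emph{The case $m=2$.} Taylor's theorem gives $v\ge1-2bt+0.9\,b^2t^2$ for $bt\le\frac12$. So in $\B$,
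\[
v-2\hat\chi\ge(1-2b+0.9\,b^2)\,t^2\ge0 .
\]
On a full ray write $q(\vartheta)=(1+\beta)q(p_0)$. Then $q\ge(1+\beta t)q(p_0)$ for $t\le1$, and the choice of $p_0$ gives $-1\le\beta\le5b$. We claim that $4\int_0^1(v-2\hat\chi)q\,t\,dt\ge(v^2q)(\vartheta)/(1-b)$. It suffices that
\[
(1-b)(1-2b+0.9\,b^2)(1+0.8\beta)-(1-0.8b)^5(1+\beta)\ge0 .
\]
This is affine in $\beta$, and clear for $\beta=-1$. For $\beta=5b$ the left side equals
\[
b^2\big(4.5-16.18b+19.952b^2-9.91232b^3+1.6384b^4\big)\ge b^2\big(4.5-16.18b+14.9b^2\big),
\]
and the last quadratic has negative discriminant. Integrating over all rays gives $4I_1\ge I_0+8I_2$, whence $I_1^2\ge2I_0I_2$.

\emph{The case $m=3$.} Here $0\le b\le\frac12$ on the rays meeting $F$, and we may take $q=1$ and $|F\cap\B|=1$. Write $I_1=J+J'$ and $I_2=X+X'$, where $J,X$ come from the full rays. On such a ray, Jensen's inequality gives $3\int_0^1vt^2dt\ge(1-0.3b)^{5/2}$. The right side is at least $1-\frac34b=15\int_0^1\hat\chi t^2dt$. It is also at least $(1-0.4b)^5/(1-b)$, since the convex function $(1-0.4b)^2/(1-0.3b)$ does not exceed the concave function $(1-b)^{2/5}$ at $b=0$ or $b=\frac12$. Hence
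\[
X\le J/5,\qquad I_0\le3J,
\]
and it remains to show that $J(5X'-2J')\le J'^2$.

Let $\zeta$ be the volume of the part of $F\cap\B$ covered by rays which are not full. Let $W(t)$ be the volume of $F\cap(p_0+t(\B-p_0))$. By the Brunn-Minkowski inequality $W^{1/3}$ is concave, and $W'(1^+)=3(1-\zeta)$. So $W(t)\le(\zeta+(1-\zeta)t)^3$, and
\[
\int_{F\cap\B}t\,dp=1-\int_0^1W\ge1-\frac{1+\zeta+\zeta^2+\zeta^3}4 .
\]
The full rays contribute $\frac34(1-\zeta)$, so the others contribute at least $\frac12\zeta-\frac14(\zeta^2+\zeta^3)$. Since $v\ge1-bt$, checking $b=0$ and $b=\frac12$ gives
\[
5\hat\chi-2v\le\tfrac12-\tfrac52t^2+bt(5t-3)\le\tfrac{29}{40}-\tfrac32t .
\]
Therefore $5X'-2J'\le\zeta\big(\frac38\zeta(1+\zeta)-\frac1{40}\big)$. Finally $J\le1-\zeta$, $J'^2\ge(\frac45)^5\zeta^2\ge\frac8{25}\zeta^2$, and for $0\le\zeta\le1$,
\[
(1-\zeta)\big(\tfrac38\zeta(1+\zeta)-\tfrac1{40}\big)=\tfrac25\zeta-\tfrac38\zeta^3-\tfrac1{40}\le\tfrac8{25}\zeta .\qedhere
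\]
\end{proof}

\begin{lemma}\label{lem:chord}
Let $y,q$ be positive functions on $[-1,1]$, and $\hat\chi=(1-t^2)/2$. Suppose that
\[
q\ge q_0:=\tfrac14\big(q(1)(1+t)^2+q(-1)(1-t)^2\big),\qquad\int yq\le2\big(q(1)+q(-1)\big).
\]
Then $\int q/y\ge\int\hat\chi q$. If in addition $y^{-1/2}$ is concave and $\int y\le4$, then $\hat\chi y\le1$ and $\int q/y\ge\frac{95}{81}\int\hat\chi q$.
\end{lemma}

\begin{proof}
Normalize $q(1)+q(-1)=4$, so that $\int q_0=\frac83$ and $\int\hat\chi q_0=\frac45$. Put $r:=\int(q-q_0)$. By the Cauchy-Schwarz inequality,
\[
\int\frac qy\ge\frac{(8/3+r)^2}8\ge\frac89+\frac23r,\qquad\text{while}\qquad\int\hat\chi q\le\frac45+\frac r2 .
\]
This gives the first claim, and also the last one when $r\ge8/13$.

Under the additional hypotheses, let $\ell\ge y^{-1/2}$ be a supporting affine function at an interior point $t$. Then $2/(\ell(1)\ell(-1))=\int\ell^{-2}\le4$. Hence $1/y(t)=\ell(t)^2\ge(1-t^2)\ell(1)\ell(-1)\ge\hat\chi(t)$. Also $\int(1\pm t)^2/y\ge4/\int y\ge1$, so $\int q_0/y\ge1$. Thus
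\[
\int q\Big(\frac1y-\frac{95}{81}\hat\chi\Big)\ge1-\frac{76}{81}-\frac{14}{81}\cdot\frac r2=\frac{5-7r}{81},
\]
which is nonnegative when $r\le8/13$.
\end{proof}

Now consider the nonnegative measure
\[
\mu:=a_1\big(\tfrac12\Phi_1+\eta\Psi\big)
\]
on $G_u$. We say that $u$ is \emph{balanced} if there is a measurable family of probability measures $\pi_{x,p}$ on $F_x$, with barycenters $\bar p$, such that
\begin{equation}\label{eq:balanced}
\int\pi_{x,p}\,d\mu\le a_0\Phi_0,
\end{equation}
and, $\mu$-almost everywhere, $p=\bar p$ if $x$ is interior to $\Omega$, while $p-\bar p$ is a nonnegative multiple of $\nu$ if $x\in\partial\Omega$.

\begin{proposition}\label{prop:balanced}
If $u$ is balanced, then
\[
\int_{G_u}(a_2\Phi_2-a_3\Phi_3)\le\frac12\int_{G_u}a_1\Phi_1+C\sqrt\eta .
\]
\end{proposition}

\begin{proof}
By \eqref{eq:weights} and Lemma \ref{lem:flux}(ii), we may replace $a_2,a_3$ by $\chi,\chi^2/2$, and discard all fibers on which $\sup\chi\le\sqrt\eta$. Then it suffices to prove, for almost every remaining fiber $F$ and some $\Lambda=1+C\sqrt\eta$, that
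\begin{equation}\label{eq:goal}
\int_{F\cap\B}\Big(\chi E_2-\frac{\chi^2}2E_3\Big)\omega\det Q\le\frac{\Lambda^2}2\int_{F\cap\B}E_1\,\omega\det Q .
\end{equation}

Because of the term $\eta\Psi$, the conditional measure of $\mu$ has positive density on $F\cap\B$. By \eqref{eq:balanced}, $\pi_{x,p}$ is concentrated where $|p'|\ge1$ and $Q_{p'}>0$. Hence $m\ge1$, and $Q>0$ on all of $F$ by concavity. If $m=1$, then $F$ contains both ends of its chord in $\B$. Indeed, otherwise $\bar p$ would lie beyond one end; at a boundary point this would be the end in the direction $\nu$, so in either case $p$ would lie beyond it too.

If $k\le3$ or $E_2\equiv0$, then \eqref{eq:goal} is clear, by Lemma \ref{lem:pfaffian}. So assume that $4\le k\le7-m$, and $q:=\omega E_2\det Q>0$. By Lemmas \ref{lem:concave} and \ref{lem:fibers}, $q$ is constant if $m=3$, and for $m=1,2$,
\begin{equation}\label{eq:q}
q((1-t)p+tp')\ge(1-t)^{3-m}q(p)+t^{3-m}q(p').
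\end{equation}
So the notation introduced at the start of this section applies. We have $\rho^2\ge\sqrt\eta/2$; for $m=2$ this follows by comparing $p_0$ with the midpoint between $p_0$ and the maximum point of $\chi$.

The function $\psi:=v^2E_2(Q_p)$ is convex on $F$. This is because $v^{2/5}$ is convex, $E_2^{-1/4}$ is concave, and $(x,y)\mapsto x^5/y^4$ is convex, increasing in $x$, and decreasing in $y$. If $x\in\partial\Omega$, then $Q_p$ is nondecreasing in the direction $\nu$, being concave and nonnegative on rays. The same holds for $q$ when $m=2$. So the choice of $p_0$ gives $\langle p_0,\nu\rangle\ge0$, and $\psi$ is nonincreasing in the direction $\nu$. In all cases, therefore, $\psi(p)\le\psi(\bar p)\le\int\psi\,d\pi_{x,p}$. Thus \eqref{eq:balanced} yields
\[
\frac12\int_{F\cap\B}v^2E_1q\le\int_Fa_0v^2q .
\]
Only full rays contribute to the right side. By \eqref{eq:chi}, $ds/dt\ge\rho^2(1-b)\ge\rho^2/2$ for $t\ge1$. Hence $1\le t\le1+4\sqrt\eta$ on the support of $a_0$. There $t^{m-1}v^2q\le\Lambda\,(v^2q)(\vartheta)$, by \eqref{eq:q} and the bounds on $b$. So the right side is at most $\Lambda I_0/\rho^2$. Setting $y:=\rho^2E_1/\Lambda$, we obtain
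\begin{equation}\label{eq:test}
\int_{F\cap\B}v^2yq\le2I_0 .
\end{equation}
On the other hand, Lemma \ref{lem:pfaffian} gives $E_1\omega\det Q\ge q/(\gamma_kE_1)$. So the right side of \eqref{eq:goal} is at least
\[
\frac{\Lambda\rho^2}{2\gamma_k}\int_{F\cap\B}\frac qy .
\]

If $k\le5$, then $E_3=0$, and the left side of \eqref{eq:goal} is $\rho^2I_2$. Thus we need $\int q/y\ge2\gamma_kI_2$. For $m=1$ this follows from \eqref{eq:test} and Lemma \ref{lem:chord}. For $m=2,3$, the Cauchy-Schwarz inequality, \eqref{eq:test}, and Lemma \ref{lem:ball} give
\[
\int_{F\cap\B}\frac qy\ge\frac{I_1^2}{2I_0}\ge\frac{m+2}{2m}I_2\ge2\gamma_kI_2,
\]
since $k\le7-m$, $\gamma_5=\frac12$, and $\gamma_4=\frac5{12}$.

If $k=6$, then $m=1$ and $\omega$ is constant. Repeating the derivation of \eqref{eq:test} with the convex function $\psi=1/\det Q$ gives $\int_{-1}^1y\,dt\le4$. Also $y^{-1/2}$ is concave, so all of Lemma \ref{lem:chord} applies. Since $-E_3\le E_1E_2/9$ and $\chi E_1=\Lambda\hat\chi y\le\Lambda$, the left side of \eqref{eq:goal} is at most $\frac{19}{18}\Lambda\rho^2I_2$. As $2\gamma_6\cdot\frac{19}{18}=\frac{95}{81}$, the proof is complete.
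\end{proof}

\section{The Total Curvature Inequality}\label{sec:true}

Let $\Gamma=\partial\Omega$ be an oval. There is a smooth function $\varphi$ on $\Omega$ with positive definite Hessian which vanishes on $\Gamma$. For instance, take a regularized maximum of $d_\Gamma^2-d_\Gamma$ near $\Gamma$ and a small multiple of $d_o^2-C$. The sets $\Omega_\tau:=\{\varphi\le(1-\tau)\min\varphi\}$, $0<\tau\le1$, are bounded by ovals $\Gamma_\tau$. They shrink to a point as $\tau\to0$, and $\Omega_1=\Omega$.

\begin{lemma}[\cite{Gu}]\label{lem:guan}
If $\psi$ is smooth, positive and bounded on $TM|_{\Omega_\tau}$, then the problem $\det\nabla^2u=\psi(x,\nabla u)$, $u|_{\Gamma_\tau}=0$, has a unique smooth solution on $\Omega_\tau$ with positive definite Hessian. It depends continuously, in $\C^2$, on smooth variations of $\tau$ and $\psi$.
\end{lemma}

\begin{proof}
Guan \cite{Gu} shows that on a compact Riemannian domain with smooth boundary, this Dirichlet problem has a smooth strictly convex solution whenever it has a strictly convex subsolution with the same boundary values. A large multiple of $\varphi-(1-\tau)\min\varphi$ is one. The linearized operator has no term of order zero, so the remaining claims follow from the maximum principle and the implicit function theorem.
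\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:true}]
We will construct a sequence of functions which become balanced in the limit. Fix a small $\tau_0>0$, to be specified below, then a small $\eta$, and let $\e,\delta>0$ be small.

\emph{Step 1: the equation.} For $\tau\in[\tau_0,1]$ and a smooth function $f>0$ on $\Omega$, let $u$ solve
\begin{equation}\label{eq:MA}
\big(a_0(|\nabla u|^2/2)+\delta\big)\det\nabla^2u=f\ \text{ in }\Omega_\tau,\qquad u=0\ \text{ on }\Gamma_\tau .
\end{equation}
The function $\tilde u(x):=\min_{x'\in\Omega_\tau}(u(x')+2d(x,x'))$ is convex and $2$-Lipschitz on $M$. The sets $G_u$ and $G_{\tilde u|\Omega_\tau}$ agree in $\{|p|<2\}$, and $\tilde u(x)=u(x)$ at such points $(x,p)$. For these points, define on $T_xM$
\[
U(y):=\tilde u(\exp_xy)-u(x)-\langle p,y\rangle+|y|^2,\qquad\kappa(y):=Z^{-1}e^{-U(y)/\e},
\]
where $Z$ makes $\kappa$ a probability density on $\log_x\Omega_\tau$. We have $|y|^2\le U\le4|y|+|y|^2$. Hence $Z\ge\e^7/C$, and $\kappa\to0$ uniformly outside any fixed neighborhood of $0$ as $\e\to0$. Let $\kappa_{x,p}$ be the density of $(\exp_x)_*(\kappa\,dy)$ on $M$, and put
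\[
f_*:=\int_{G_u}\kappa_{x,p}\,d\mu(x,p),\qquad\text{so that}\qquad\int_{\Omega_\tau}f_*=\mu(G_u).
\]
By Lemma \ref{lem:flux}(ii), $f_*$ is bounded and Lipschitz on $\Omega$, with a constant $A$ independent of $\tau,f,\delta$.

Put $L:=2\diam\Omega$. Choose a continuous function $\tau_*\colon\R\to[\tau_0,1]$ which equals $1$ on $[-L,\infty)$, and $\tau_0$ on $(-\infty,-L-1]$. Take a finite smooth partition of unity $\phi_i$ on $\Omega$, with supports of diameter less than $\delta/A$ containing points $x_i$. Let $f=\delta+\sum f_i\phi_i$, where $f_i\in[0,A]$. The continuous map $(\tau,f_i)\mapsto(\tau_*(\min u),f_*(x_i))$ has a fixed point by Brouwer's theorem. From now on $u$ is the corresponding solution. Thus
\begin{equation}\label{eq:fixed}
f_*\le f\le f_*+2\delta,\qquad\tau=\tau_*(\min u).
\end{equation}

\emph{Step 2: a priori bounds.} The set $G_u$ consists of the graph of $\nabla u$, where $\Phi_0=\det\nabla^2u\,dx$, and the rays $t\nu$, $t\ge|\nabla u|$, over $\Gamma_\tau$, where $\Phi_0=t^6GK\,dt\,d\sigma$. Let $T$ be the integral of $a_0\Phi_0$ over the rays. Then $T\le c_\eta\G(\Gamma_\tau)$. If $\min u\le-L$, then $|\nabla u|\ge2$ on $\Gamma_\tau$ by convexity, and $T=0$. By \eqref{eq:MA} and \eqref{eq:fixed}, the integral of $a_0\Phi_0$ over the graph is at most $\mu(G_u)+2\delta|\Omega|$. So Lemma \ref{lem:flux} gives
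\begin{equation}\label{eq:key}
c_\eta|\Sp^6|\le T+\int_{G_u}\Big(a_2\Phi_2-a_3\Phi_3-\frac12a_1\Phi_1\Big)+C(\eta+\delta).
\end{equation}
If $\min u\le-L-1$, then $T=0$ and $\tau=\tau_0$. The right side of \eqref{eq:key} is then at most $C((\diam\Omega_{\tau_0})^4+\eta+\delta)$. We choose $\tau_0$ so small that this is impossible. Hence $-L-1\le u\le0$.

For fixed $\e$, it follows that
\begin{equation}\label{eq:delta}
\delta\int_{\Omega_\tau}\det\nabla^2u\to0\qquad\text{as }\delta\to0 .
\end{equation}
Indeed, the points within distance $r$ of $\Gamma_\tau$ contribute at most $C(A+1)r$, by \eqref{eq:MA}. Elsewhere $|\nabla u|\le(L+1)/r$, so the contribution tends to $0$ by Lemma \ref{lem:flux}(ii).

\emph{Step 3: the limit is balanced.} Let $\e_i\to0$, and choose $\delta_i\to0$ so that the quantity in \eqref{eq:delta} tends to $0$. Passing to a subsequence, $\tau_i\to\tau$ and $\tilde u_i$ converges locally uniformly. Let $u_\infty$ be the restriction of the limit to $\Omega_\tau$. By Lemma \ref{lem:flux}(iii), the measures $a_j\Phi_j$ and $\mu$ of $u_i$ converge weakly to those of $u_\infty$.

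Let $\pi_i$ be the distribution of $\big((x,p),(x',\nabla\tilde u_i(x'))\big)$ under the measure $\kappa_{x,p}(x')\,dx'\,d\mu_i(x,p)$, where $x'\in\Omega_{\tau_i}$. Its first marginal is $\mu_i$. By \eqref{eq:MA}, \eqref{eq:fixed} and \eqref{eq:delta}, its second marginal is at most $a_0\Phi_0$ plus a measure whose mass tends to $0$. So a subsequential limit $\pi$ has first marginal $\mu$, has second marginal at most $a_0\Phi_0$, and is concentrated on $\{x=x'\}$. Its conditional measures $\pi_{x,p}$ satisfy \eqref{eq:balanced}.

To locate their barycenters, apply the divergence theorem to $\kappa$ on $D:=\log_x\Omega_{\tau_i}$:
\[
\int_D\big((d\exp_x)^*\nabla\tilde u_i-p+2y\big)\kappa\,dy=-\e_i\int_{\partial D}\kappa\,\nu_D .
\]
Let $Y$ be a continuous vector field with $\langle Y,\nu\rangle>0$ on $\Gamma_\tau$. For large $i$, we have $\langle Y(x),\nu_D\rangle\ge0$ on the part of $\partial D$ in a fixed neighborhood of $0$. The rest of the boundary integral tends to $0$. Hence, uniformly in $(x,p)$,
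\[
\langle Y(x),p\rangle-\int_{\Omega_{\tau_i}}\langle Y,\nabla\tilde u_i\rangle\,\kappa_{x,p}\ge-o(1).
\]
Integrate against nonnegative continuous functions of $(x,p)$ and pass to the limit. This gives $\langle Y(x),p-\bar p\rangle\ge0$ for $\mu$-almost every $(x,p)$. Using a countable dense set of such fields $Y$, we conclude that $u_\infty$ is balanced.

\emph{Step 4: conclusion.} By Proposition \ref{prop:balanced} and \eqref{eq:key},
\[
\liminf T_i\ge c_\eta|\Sp^6|-C\sqrt\eta>0 .
\]
So for large $i$ we have $\min u_i>-L$, which means that $\tau_i=1$. Thus $T_i\le c_\eta\G(\Gamma)$, and $\G(\Gamma)\ge|\Sp^6|-C\sqrt\eta$. Letting $\eta\to0$ finishes the proof.
\end{proof}

\begin{note}\label{note:four}
For $n=4$ the method is much shorter, and gives more. Let $\phi:=\sum_{a<b}|K_{ab}|/(\kappa_a\kappa_b)$, where $\kappa_a$ are the principal curvatures of an oval $\Gamma$, and $K_{ab}$ are the sectional curvatures of $M$ in a principal frame. Then
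\begin{equation}\label{eq:four}
\int_\Gamma\frac{GK}{(1+\phi/3)^{3/2}}\ge|\Sp^3| .
\end{equation}
To see this, put $w:=(1-|p|^2)_+$, and use $a_0=15w^{1/2}$, $a_1=5w^{3/2}$, $a_2=w^{5/2}$. Then $\int_{G_u}\Phi=4\pi^2$, as in Lemma \ref{lem:flux}. Let $P$ be the Pfaffian of $M$. By Lemma \ref{lem:pfaffian}, the density of $\Phi$ on the graph of $\nabla u$ is at most $\big((a_0\det\nabla^2u)^{1/2}-(a_2P)^{1/2}\big)^2$. This becomes uniformly small if $u$ is given by Lemma \ref{lem:guan}, with $\psi$ uniformly close to $Pw^2/15$. Each boundary ray contributes
\[
GK\int_{|\nabla u|}^\infty(a_0t^3-a_1t\phi)\,dt=GK\big(5w^{3/2}-(3+\phi)w^{5/2}\big)\le\frac{2\,GK}{(1+\phi/3)^{3/2}},
\]
where $w$ is evaluated at $\nabla u$. This proves \eqref{eq:four}.
\end{note}

\section{Counterexamples in Higher Dimensions}\label{sec:false}

Let $\Sigma\subset M$ be a closed connected submanifold of codimension at least $2$. For a normal vector $\xi$, put $\II_\xi(X,X):=\langle\nabla_X\xi,X\rangle$. Let $N(\Sigma)$ be the set of unit normals $\xi$, at points $x\in\Sigma$, such that
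\begin{equation}\label{eq:chords}
\langle\xi,\log_xx'\rangle\le0\qquad\text{for all }x'\in\Sigma .
\end{equation}
Letting $x'\to x$ shows that \eqref{eq:chords} implies $\II_\xi\ge0$.

\begin{lemma}\label{lem:hull}
For every $\e>0$ there is an oval $\Gamma\subset M$ with $\G(\Gamma)\le\int_{N(\Sigma)}\det\II_\xi+\e$, where the integral refers to the volume of the unit normal bundle.
\end{lemma}

\begin{proof}
For small $\delta$, let $X$ be the smooth boundary of the tube of radius $\delta$ about $\Sigma$, and $X_0$ be the boundary of its convex hull. By Kleiner's lemma \cite{Kl}, \cite[Prop.~6.6]{GS}, the total curvatures of the outer parallel hypersurfaces of $X_0$, which are convex and $\C^{1,1}$, converge to $\int_{X\cap X_0}GK$. Identify $X$ with the unit normal bundle of $\Sigma$. As $\delta\to0$, the density $GK\,d\sigma$ converges uniformly to $\det\II_\xi$. At points of $X\cap X_0$ the normal of $X$ supports the convex hull, so all limits of such points lie in the closed set $N(\Sigma)$. Now apply Lemma \ref{lem:ovals}.
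\end{proof}

For a nonzero bivector $Z=X\wedge Y$, write $\cR(Z):=R(X,Y,X,Y)$. We will use a standard device to make metrics complete. If $\cR\le0$ and $\psi\ge0$ is convex, then the formulas for a conformal change show that the metric $e^{2\psi}g$ satisfies
\begin{equation}\label{eq:conformal}
\tilde\cR(Z)\le\cR(Z)-|Z|^2\tr_Z\nabla^2\psi,
\end{equation}
and that $e^{2\psi}$ is convex in the new metric. Here $\tr_Z$ is the trace on the plane of $Z$.

The next lemma spends some negative curvature in order to bend $M$ into a saddle in one more dimension, while hardly changing its geodesics.

\begin{lemma}\label{lem:saddle}
Let $\alpha,\beta$ be $1$-forms on a Cartan-Hadamard manifold $(M,g)$, with $\cR+j(\alpha\wedge\beta)^2<0$ on all planes, for some $j\ge1$. Let $\Sigma\subset M$ be compact. For small $\e>0$ there is a Cartan-Hadamard metric on a neighborhood $M'$ of $\Sigma\times\{0\}$ in $M\times\R$, such that:
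\begin{enumerate}
\item[(i)] $\cR'+(j-1)(\alpha\wedge\beta)^2<0$ on all planes;
\item[(ii)] near $\Sigma$, the hypersurface $M\times\{0\}$ has induced metric $g$, unit normal $\partial_y$, and second fundamental form $\alpha^2-\beta^2$;
\item[(iii)] $\log'_xx'\to\log_xx'$ as $\e\to0$, uniformly for $x,x'\in\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $b$ be a smooth nondecreasing function with $b=0$ on $(-\infty,-1]$ and $b=1$ on $[0,\infty)$. For $|y|<2\e$, over a large ball in $M$, consider $g_y+dy^2$, where $g_0=g$ and
\[
B:=\tfrac12\partial_yg_y=\e^{-1/2}y\,g+b(y/\e)\,\alpha^2-b(-y/\e)\,\beta^2 .
\]
As $\e\to0$, the metrics $g_y$ converge smoothly to $g$, while $B$ and its derivatives along $M$ stay bounded, and $\partial_yB\ge\e^{-1/2}g$. Every plane has a basis $X$, $Y+t\partial_y$, where $X\perp Y$ are tangent to $M$ and $|X|=1$. We have
\[
B(X,X)B(Y,Y)-B(X,Y)^2\ge-(\alpha\wedge\beta)(X,Y)^2-o(1)|Y|^2 .
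\]
So the Gauss, Codazzi and Riccati equations give
\[
\cR'\big(X\wedge(Y+t\partial_y)\big)\le\cR(X\wedge Y)+(\alpha\wedge\beta)(X,Y)^2+o(1)|Y|^2+C|t||Y|-(\e^{-1/2}-C)t^2 .
\]
By compactness, (i) holds for this metric when $\e$ is small. Property (ii) is immediate.

The Hessian of $y$ is $B$, so $|y|$ is convex where $|y|\ge\e$. Also $w:=d_o(x)^2+\Lambda y^2$ is convex, for a large fixed $\Lambda$ and small $\e$, since the mixed terms of its Hessian are bounded. Fix $c$ with $d_o^2<c$ on $\Sigma$. Let $\theta$ be a smooth convex function on $(-\infty,1)$ which vanishes precisely on $(-\infty,0]$, and satisfies $\int_0^1e^{\theta}=\infty$. On the contractible set $M':=\{w<c+1,\ |y|<2\e\}$, multiply the metric by $e^{2\psi}$, where
\[
\psi:=\theta(w-c)+\theta(|y|/\e-1).
\]
The result is complete, and satisfies (i) by \eqref{eq:conformal}. Furthermore, the set $\{\psi=0\}$, where the metric is unchanged, is convex.

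Thus the geodesics $(x(t),y(t))$, $0\le t\le1$, joining points of $\Sigma$ have bounded speed, and satisfy $|y|\le\e$ and $\ddot y=B(\dot x,\dot x)$. Hence $|\dot y|\le C\sqrt\e$. The covariant acceleration of $x(t)$ with respect to $g_y$ is $-2\dot yB\dot x$, which tends to $0$. So these curves converge in $\C^1$ to the geodesics of $M$, which gives (iii).
\end{proof}

Next we describe the $4$-manifold to which this lemma will be applied. Let $\sigma_1,\sigma_2,\sigma_3$ be the standard coframe of the unit sphere $\Sp^3$, with $d\sigma_1=2\sigma_2\wedge\sigma_3$ and cyclically. On the unit ball of $\R^4$, put $h:=(1-r^2)^{-1/2}$ and
\begin{equation}\label{eq:metric}
g:=dr^2+r^2\big(\sigma_1^2+\sigma_2^2+h^2\sigma_3^2\big).
\end{equation}
This is the Euclidean metric plus $h^2(r^2\sigma_3)^2$, so it is smooth at the origin. We use the orthonormal coframe $e^0=dr$, $e^1=r\sigma_1$, $e^2=r\sigma_2$, $e^3=rh\sigma_3$.

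\begin{lemma}\label{lem:model}
The metric \eqref{eq:metric} satisfies $\cR(Z)=-3h^2(Z_{12}+hZ_{03})^2$. The spheres about the origin have principal curvatures $1/r$, $1/r$, $h^2/r$, and total curvature $2\pi^2h^3$.
\end{lemma}

\begin{proof}
We have $h'=rh^3$ and $(rh)'=h^3$. The connection forms, defined by $de^a=-\omega_{ab}\wedge e^b$, are
\[
\omega_{10}=\sigma_1,\quad\omega_{20}=\sigma_2,\quad\omega_{30}=h^3\sigma_3,\quad
\omega_{23}=h\sigma_1,\quad\omega_{31}=h\sigma_2,\quad\omega_{12}=(2-h^2)\sigma_3 .
\]
This gives the second claim. With $e^{ab}:=e^a\wedge e^b$, the curvature forms are
\begin{gather*}
\Theta_{12}=-3h^2e^{12}-2h^3e^{03},\qquad\Theta_{03}=-2h^3e^{12}-3h^4e^{03},\\
\Theta_{01}=h^3e^{23},\qquad\Theta_{23}=h^3e^{01},\qquad\Theta_{02}=h^3e^{31},\qquad\Theta_{31}=h^3e^{02}.
\end{gather*}
The first claim now follows from the Pl\"ucker relation $Z_{01}Z_{23}+Z_{02}Z_{31}+Z_{03}Z_{12}=0$.
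\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:false}]
Put $m:=n-4\ge4$. Fix $r_0\in(\frac12,1)$, and let $h_0:=h(r_0)$ and $\Sigma:=\{r=r_0\}$.

Let $\psi=\delta r^2+\psi_1(r)$, where $\delta>0$, and $\psi_1$ is smooth, convex, and zero near $r=0$. We require that $\psi_1''\ge3h^4$ on an interval $J$ about $r_0$. We also require that $\psi_1$ blows up at some $r_1\in(r_0,1)$, so fast that $e^{2\psi}g$ is complete on $M_0:=\{r<r_1\}$. By \eqref{eq:conformal}, $M_0$ is a Cartan-Hadamard manifold of negative curvature. For $r\in J$ it satisfies
\[
\cR(Z)<-3h^2(Z_{12}+hZ_{03})^2-3h^4Z_{03}^2\le-\tfrac32h^2Z_{12}^2 .
\]
Taking $\delta$ and $J$ small, we can make $\psi(r_0)$ and $\psi'(r_0)$ as small as we like. So we may assume that, in $M_0$,
\[
\II_\nu(e_1,e_1)=\II_\nu(e_2,e_2)\le3,\qquad\int_\Sigma\det\II_\nu\le3\pi^2h_0^3,
\]
where $e_a$ is dual to $e^a$. Let $0\le\zeta(r)\le1$ be smooth and supported in $J$, with $\zeta(r_0)=1$. Set
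\[
\alpha:=\zeta\,m^{-1/4}h^{1/2}e^1,\qquad\beta:=\zeta\,m^{-1/4}h^{1/2}e^2 .
\]
Then $\cR+m(\alpha\wedge\beta)^2<0$ on $M_0$. Hence we may apply Lemma \ref{lem:saddle} $m$ times, with parameters $\e_1,\dots,\e_m$. This yields Cartan-Hadamard manifolds $M_1,\dots,M_m$ of negative curvature which contain $\Sigma$, with $\dim M_m=n$.

In $M_j$, a normal vector of $\Sigma$ has the form $\xi=t\nu+\sum_{i\le j}s_i\partial_{y_i}$, and
\begin{equation}\label{eq:II}
\II_\xi=t\,\II_\nu+(s_1+\dots+s_j)\frac{h_0}{\sqrt m}\big((e^1)^2-(e^2)^2\big).
\end{equation}
We claim that the $\e_j$ can be chosen successively so that every normal $\xi$ with $|\xi|\le1$ which satisfies \eqref{eq:chords} in $M_j$ obeys
\begin{equation}\label{eq:narrow}
|s_1+\dots+s_i|<\frac{4\sqrt m}{h_0}\qquad\text{for all }1\le i\le j .
\end{equation}
For $i=j$ this follows from \eqref{eq:II}, since $\II_\xi\ge0$. Suppose that it fails for some $i<j$, along a sequence $\e_j\to0$. Take a limit of the offending normals, and drop its last component. By Lemma \ref{lem:saddle}(iii), the resulting vector satisfies \eqref{eq:chords} in $M_{j-1}$, but violates \eqref{eq:narrow}. This contradicts the induction hypothesis, and proves the claim.

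The $m$ conditions \eqref{eq:narrow} in $M_m$ confine $\xi$ to a subset of the unit normal sphere $\Sp^m$ of measure at most $C_mh_0^{-m}$. On $N(\Sigma)$ we also have $0\le\det\II_\xi\le\det\II_\nu$, by \eqref{eq:II}. Therefore
\[
\int_{N(\Sigma)}\det\II_\xi\le3\pi^2C_m\,h_0^{3-m}.
\]
Since $m\ge4$, the right side tends to $0$ as $r_0\to1$. Lemma \ref{lem:hull} completes the proof.
\end{proof}

\begin{note}
The spheres of the metric \eqref{eq:metric} have $\phi=3(h^2-1)$, in the notation of Note \ref{note:four}. So they all give equality in \eqref{eq:four}. The exponent $3/2$ there, and the exponent $3-m$ above, reflect the same threshold $m=3$.
\end{note}

\end{document}
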